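# Integrable systems of quadratic type and rank 2 irregular Higgs bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Hitchin systems of rank 2 meromorphic Higgs bundles, on curves of any genus and with arbitrary twisted or untwisted poles, by one inequality. An indecomposable non-constant integrable system over $\mathbb C^r$, $r\ge5$, is isogenous to such a system if and only if its special Kähler metric is bounded below by a positive multiple of $|du|^2/(1+|u|)$. We assume neither algebraicity, nor a $\mathbb C^\times$-action, nor that the fibers come from curves. The proof uses a definite lattice attached to each line in the base and the half-derivatives of the periods.

## 1. Introduction

Ivanics, Stipsicz and Szabó [ISS] determined the moduli spaces of rank 2 Higgs bundles over $\mathbb CP^1$ with a single pole of order 4. These are complements of a fiber of type $\widetilde E_7$ or $\widetilde E_8$ in a rational elliptic surface. That description mentions no Higgs field, and it raises a question in every dimension: which integrable systems are Hitchin systems of rank 2?

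Let $B=\mathbb C^r$, and let $U\subset B$ be the complement of a proper closed analytic subset. An *integrable system over $B$* is a proper submersion $H:M\to U$ from a holomorphic symplectic manifold whose fibers are Lagrangian abelian varieties with a locally constant polarization. Nothing is assumed over $B\setminus U$.

Contracting the symplectic form with a lift of a vector $x\in B$ gives a holomorphic 1-form $\omega_x(u)$ on the fiber $M_u$. Its Hodge norm is the length of $x$ in the special Kähler metric [Fr]. We say that the system is of *quadratic type* if, for some $c>0$,
$$\|\omega_x(u)\|^2\ \ge\ c\,\frac{|x|^2}{1+|u|}\qquad (x\in B,\ u\in U). \tag{Q}$$
The complement of a fiber of type $\widetilde E_8$, $\widetilde E_7$, $\widetilde E_6$ or $\widetilde D_n$ in a rational elliptic surface is of quadratic type. There the norm decays with exponent $\frac16,\frac14,\frac13$ or $\frac12$ respectively. For the other Kodaira fibers it decays faster.

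The functionals $x\mapsto\int_\gamma\omega_x$, for $\gamma\in H_1(M_u,\mathbb Q)$, form the *period space* $\Gamma_u\subset B^*$. Two systems are *isogenous* if an affine isomorphism of the bases identifies their period spaces. A system is *constant* if it is isogenous to the cotangent bundle of an abelian variety. It is *indecomposable* if it is not isogenous to a product.

Let $C$ be a compact Riemann surface and $D$ an effective divisor with $\deg K(D)>0$. Fixing the polar parts of trace-free rank 2 Higgs fields with poles on $D$ leads to an affine space
$$B=q_0+H^0(C,K^2(D)),\qquad q_0\in H^0(C,K^2(2D)). \tag{1.1}$$
We require the general $q\in B$ to have simple zeros as a section of $K^2(2D)$. This allows tame, untwisted and twisted poles. The Hitchin fibration over $B$, with spectral curves $y^2=q$, is a *rank 2 Hitchin system*. The systems of [ISS] have $C=\mathbb CP^1$ and $D=4\cdot\{\mathrm{pt}\}$.

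**Theorem 1.1.** *Every rank 2 Hitchin system is of quadratic type. Conversely, every indecomposable non-constant integrable system of quadratic type over $\mathbb C^r$ with $r\ge5$ is isogenous to a rank 2 Hitchin system.*

**Theorem 1.2.** *Every integrable system of quadratic type is isogenous to a product of a constant system, rank 2 Hitchin systems, and indecomposable systems of quadratic type with $r\le4$.*

Condition (Q) can be checked on the total space.

**Corollary 1.3.** *Let $M$ be a hyperkähler manifold and $H:M\to\mathbb C^r$, $r\ge5$, a proper holomorphic Lagrangian fibration with a relatively ample line bundle. Assume that it is indecomposable and non-constant, and that*
$$|dH|^2\le \mathrm{const}\cdot(1+|H|). \tag{1.2}$$
*Then $\mathbb C^r$ is affinely isomorphic to a Hitchin base (1.1). Over a dense open subset of this base, $M$ is a finite unramified cover of a corresponding moduli space of rank 2 Higgs bundles with fixed determinant.*

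**Remark 1.4.** In rank 2, the hyperkähler metrics of Biquard and Boalch [BB] satisfy (1.2), see Subsection 5.3. The bound $r\ge5$ is optimal, see Subsection 5.4. We do not classify the factors with $r\le4$. Our conclusions concern the fibration up to isogeny and do not identify the hyperkähler metric.

Section 2 reduces the problem to an irreducible local system on the complement of an algebraic hypersurface. In Section 3 we attach a Weyl group to a general line of $B$ and show that it is not of type $E$. Section 4 introduces the half-derivatives of the periods and proves that this Weyl group has rank at least $r-1$. In Section 5 we reconstruct $C$, $D$ and $q_0$.

We end the introduction with the related literature.

For $r=1$, the description of [ISS] was followed by the metric asymptotics of Chen and Li [CL] and by Cao's work on Boalch's modularity conjecture [Cao]. These results belong to the geometry of elliptic surfaces and hyperkähler 4-manifolds. In higher dimension, Hurtubise [Hu], Hurtubise and Markman [HM] and Markushevich [Mk] recover a surface from a system that is already given by Jacobians or Prym varieties, under further hypotheses. Here the curves are part of the conclusion.

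Theorem 1.1 has a physical precursor in the work of Cecotti and Vafa [CV]. They use quivers to argue that, with finitely many exceptions apart from quivers with two nodes, "complete" $\mathcal N=2$ theories come from rank 2 Hitchin systems. Scale-invariant systems with $r=2$ are studied in [AM].

Our main tool is Katz's middle convolution [Ka]. Lam, Landesman and Litt [LLL] combined it with Hodge theory to produce finite reflection groups from rank 2 local systems. The effect of a half-derivative on periods is familiar from the stabilization of singularities.

## 2. Preparatory material

### 2.1. Periods

Put $V=R^1H_*\mathbb Q$ and $\mathcal V=V\otimes\mathcal O_U$. Denote the Hodge subbundle by $F\subset\mathcal V$ and the polarization by $\langle\,,\rangle$. The map $x\mapsto\omega_x$ trivializes $F$. The periods are closed 1-forms on $U$, which means that
$$\nabla_x\omega_y=\nabla_y\omega_x. \tag{2.1}$$
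Conversely, a polarized integral variation of weight one with such a trivialization defines an integrable system, namely the quotient of $T^*U$ by the integral periods [Fr].

A covector $\xi\in B^*$ is a section of $F^*=\mathcal V/F$, and (Q) is equivalent to
$$\|\xi\|\le \mathrm{const}\cdot|\xi|\,(1+|u|)^{1/2}. \tag{2.2}$$

For a rank 2 Hitchin system, $V_q$ is the anti-invariant part $H^1(Y_q)^-$ of the cohomology of the spectral curve. Up to a constant, $\omega_x=x/y$ for $x\in H^0(K^2(D))$ [BNR, Mm]. Hence $\|\omega_x\|^2$ is a multiple of $\int_C|x|^2/|q|$. Restricting this integral to a fixed closed disc disjoint from $D$ gives (Q). This proves the first assertion of Theorem 1.1.

### 2.2. Hodge theory and middle convolution

We use the following facts about polarized integral variations of weight one.

**(H1)** For a holomorphic section $s$ of $\mathcal V/F$, the function $\log\|s\|$ is plurisubharmonic. The variation extends across any proper analytic subset across which its local system extends [Sc].

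**(H2)** On a punctured disc with coordinate $\tau$, the monodromy is quasi-unipotent. Flat sections grow at most like powers of $|\log|\tau||$ on sectors, and invariant ones are bounded. The bundle $\mathcal V/F$ has an *adapted frame* $\sigma_i$. This means that $\|\sum f_i\sigma_i\|$ equals $\max|f_i||\tau|^{a_i}$ up to powers of $|\log|\tau||$, and that each $e^{2\pi\sqrt{-1}a_i}$ is an eigenvalue of the monodromy [Sc].

**(H3)** Over a quasi-projective base the local system is semisimple, and its isotypic components are subvariations [De].

**(H4)** For a variation $N$ on a punctured projective line, the space $IH(N)=H^1(\mathbb CP^1,j_*N)$ is a polarized Hodge structure of weight two. It is computed by $L^2$ forms and injects into the cohomology of the punctured line. Its $(2,0)$-part consists of the holomorphic $L^2$ one-forms with values in the Hodge bundle [Zu].

Let $\mathcal K_t$ be the rank one rational local system of branches of $\sqrt{\tau-t}$. The *middle convolution* $MC(N)$ of a local system $N$ on $\mathbb C\setminus S$ is the local system on $\mathbb C\setminus S$ with stalks $IH(N\otimes\mathcal K_t)$.

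**(K)** Suppose that $N$ is semisimple and that each of its complex irreducible summands has at least two singular points in $\mathbb C$. Then $MC(N)$ has the same properties, and $MC(MC(N))\cong N$. At a point of $S$, the monodromy of $MC(N)$ modulo its invariants is isomorphic to $-1$ times that of $N$ modulo its invariants [Ka, DR].

### 2.3. Algebraicity and splitting

From now on the system is of quadratic type.

**Lemma 2.1.** *Let $\ell$ be an affine line meeting $U$, with coordinate $\tau$. Let $s$ be a holomorphic section of $\mathcal V/F$ over $\ell\cap U$ with $\|s\|\le\mathrm{const}\cdot(1+|\tau|)^{1/2}$. If $s$ has a zero, then $s=0$.*

*Proof.* If $s(t)=0$, then $\log\|s\|-\log|\tau-t|$ extends to a subharmonic function on $\mathbb C$. It tends to $-\infty$ at infinity, so it is identically $-\infty$. ∎

**Proposition 2.2.** *The data $(V,F,\omega)$ extend to $B\setminus\Delta$, where $\Delta$ is a possibly empty algebraic hypersurface with non-trivial monodromy around each component.*

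*Proof.* On the moduli space of abelian varieties with the given polarization type, choose a cusp form that does not vanish identically on the image of the period map [BaB]. Its invariant norm is bounded and tends to zero at the boundary. Its pull-back is $f\cdot(\omega_1\wedge\dots\wedge\omega_r)^k$, where $k$ is the weight and $f$ is holomorphic on $U$. By (Q) we have $|f|\le\mathrm{const}\cdot(1+|u|)^{kr/2}$, so $f$ is a non-zero polynomial.

Consider a general point of a divisorial component of $B\setminus U$ at which $f\ne0$. Near this point the Gram matrix of the $\omega_i$ is bounded below and its determinant is bounded above. So the matrix is bounded, and the period map stays in a compact set.

The local monodromy therefore has finite order, and the variation extends after a cyclic ramified base change. The $\omega_i$ form a frame of the extended Hodge bundle which is invariant under the deck group. Hence the monodromy is trivial.

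All components with non-trivial monodromy thus lie in $\{f=0\}$. Let $\Delta$ be their union. By (H1) the variation extends to $B\setminus\Delta$. The constant covectors extend by (2.2), and they remain a frame by Lemma 2.1. ∎

We now put $U=B\setminus\Delta$.

**Proposition 2.3.** *A splitting $V=V_1\oplus V_2$ of polarized variations makes the system isogenous to a product of two systems of quadratic type. If $\Delta=\emptyset$, the system is constant.*

*Proof.* Let $P$ be the orthogonal projector onto $V_1$, and let $\xi\in B^*$. Choose $\xi'\in B^*$ that agrees with $P\xi$ at one point. Lemma 2.1 gives $P\xi=\xi'$ everywhere. Thus $B=B_1\oplus B_2$, with $\omega_x\in\mathcal V_i$ for $x\in B_i$.

For $x\in B_1$ and $y\in B_2$, both sides of (2.1) lie in $\mathcal V_1\cap\mathcal V_2=0$. So the periods of $V_i$ are pulled back from $B_i$. The factors inherit (Q) by restriction to a slice.

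If $\Delta=\emptyset$, the variation is constant by Liouville's theorem. The covectors are then entire functions of growth $|u|^{1/2}$, so they are constant. ∎

**Lemma 2.4.** *Let $\ell\not\subset\Delta$ be a line. At each $t\in\ell\cap\Delta$ there is a basis $x_i$ of $B$ with $\|\omega_{x_i}\|=|\tau-t|^{-a_i+o(1)}$. At infinity there is a basis with $\|\omega_{x_i}\|=|\tau|^{-a_i+o(1)}$. In both cases $0\le a_i\le\frac12$, and $e^{2\pi\sqrt{-1}a_i}$ is an eigenvalue of the local monodromy.*

*Proof.* By (H2) and (2.2), a non-zero constant covector has norm $|\tau-t|^{a+o(1)}$ at $t$ and $|\tau|^{a'+o(1)}$ at infinity, with $a\ge0$ and $a'\le\frac12$. Subharmonicity gives $0\le a'$ and $a\le a'$.

Choose a basis of $B^*$ compatible with the filtration by these exponents. Distinct exponents are incongruent modulo $\mathbb Z$, so the leading terms of the basis are independent. It is therefore an adapted frame, and we take its dual basis. ∎

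## 3. Fibrations over lines

We call a line *good* if it meets $\Delta$ in $\deg\Delta$ distinct points. By the Zariski–Lefschetz theorem, a good line carries the whole monodromy group of $V$.

### 3.1. A definite lattice

Let $\ell\not\subset\Delta$ be a line, and let $t\in\ell\cap U$. Put
$$\Lambda_t=IH(V|_\ell\otimes\mathcal K_t).$$
This rational vector space has a natural lattice and a symmetric intersection form. We use the form to identify it with its dual.

**Proposition 3.1.** *The Hodge structure $\Lambda_t$ is of type $(1,1)$. In particular, its intersection form is definite.*

*Proof.* A class of type $(2,0)$ is an $L^2$ form $\omega_{X(\tau)}(\tau-t)^{-1/2}d\tau$. Here $X$ is a $B$-valued function, holomorphic away from the punctures. By (Q),
$$\int_{\mathbb C}\frac{|X(\tau)|^2}{(1+|\tau|)\,|\tau-t|}\,d^2\tau<\infty .$$
Local integrability makes $X$ entire. Integrability at infinity then forces $X=0$. ∎

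Let $c$ be a simple positively oriented loop in $\ell\cap U$, based at $t$, with monodromy $\gamma$. Transporting $v\in V_t$ along $c$ gives a twisted chain with both ends at $t$. The monodromy at $t$ is $-1$, so this chain defines a class $[v,c]\in\Lambda_t$.

Two such loops that meet only at $t$ have an intersection number concentrated there. Each pair of rays at $t$ contributes $\pm\frac12$ times the pairing of its coefficients, according to the order of the rays. We normalize the signs so that $\Lambda_t$ is positive definite and
$$([v,c],[w,c'])=\begin{cases}\frac12\langle(\gamma+1)v,(\gamma'-1)w\rangle&\text{if $c'$ lies inside $c$, or $c'=c$,}\\[2pt] \pm\frac12\langle(\gamma-1)v,(\gamma'-1)w\rangle&\text{if the loops bound disjoint discs.}\end{cases} \tag{3.1}$$
In particular, $[v,c]^2=\langle v,\gamma v\rangle$.

Choose distinguished loops $c_j$ around the points $t_j$ of $\ell\cap\Delta$, each lying inside or outside $c$. Denote their monodromies by $T_j$.

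**Lemma 3.2.** *The form $\langle v,\gamma v\rangle$ is positive semidefinite, with radical $\ker(\gamma^2-1)$. Moreover:*

1. *If $\gamma v=v$, then $T_jv=v$ for all $t_j$ inside $c$.*
2. *If $\gamma v=-v$, then $T_jv=v$ for all $t_j$ outside $c$.*
3. *If $v\neq0$ is a complex vector with $\gamma v=\lambda v$ and $\lambda\ne\pm1$, then $(\lambda-\lambda^{-1})\langle\bar v,v\rangle>0$.*
4. *On the generalized $1$-eigenspace of $\gamma$ we have $(\gamma-1)^2=0$.*

*Proof.* The form is $[v,c]^2$, and its bilinear form is $\frac12\langle v,(\gamma-\gamma^{-1})w\rangle$. This gives the first statement and (3).

In (1) and (2) the class $[v,c]$ has square zero, so it vanishes. By (3.1), $v$ is then orthogonal to $\operatorname{im}(T_j-1)$ for the stated indices $j$, which means that $T_jv=v$.

Finally, $\gamma$ preserves a definite form on $V_t/\ker(\gamma^2-1)$, so it is semisimple there. This gives (4). ∎

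### 3.2. Local monodromy

Until the end of Subsection 5.2, the system is indecomposable and non-constant, and $r\ge2$. Thus $V$ is a simple variation and $\Delta\ne\emptyset$.

**Proposition 3.3.** *The rational local system $V$ is irreducible. The monodromy $T$ around a component of $\Delta$ is either a transvection, or has order $3$, $4$ or $6$ with $\operatorname{rk}(T-1)=2$.*

*Proof.* Near a general point of the component, choose coordinates in which $\Delta=\{u_1=0\}$ and the $u_1$-curves are parallel good lines. Let $\mu=\sum\mu_i\,du_i$ be a period. By Lemma 2.4, $\mu_1$ is a finite sum of terms $u_1^a(\log u_1)^kg$, with $a\ge-\frac12$ and $g$ holomorphic. Since $\mu$ is closed,
$$\mu_i=m_i(u_2,\dots,u_r)+\int_0^{u_1}\partial_i\mu_1\,du_1\qquad(i\ge2).$$
The integral tends to zero on every sector. Hence, in a flat frame, the sections $\omega_{\partial_2},\dots,\omega_{\partial_r}$ converge to $T$-invariant vectors.

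These limits are mutually orthogonal for $\langle\,,\rangle$. By (Q), their Gram matrix for the Hermitian form of the polarization is definite. Together with their conjugates they therefore span a non-degenerate real subspace of dimension $2r-2$, on which $T=1$. On the orthogonal plane, $T$ is a quasi-unipotent element of $SL_2(\mathbb R)$ with integer trace.

By (H3), $V$ is isotypic. Suppose that $T$ has the eigenvalue $-1$. Lemma 3.2(2), applied on a good line, gives a local subsystem of rank one. Then $T=-1$ on all of $V$, contradicting $r\ge2$. So $T$ has one of the stated types.

In each case $\operatorname{im}(T-1)$ is an irreducible $\mathbb Q[T]$-module. Hence the isotypic system $V$ has multiplicity one. ∎

By Lemma 3.2(1), the monodromy at infinity of a good line does not have the eigenvalue $1$. Lemma 2.4 now shows that, for some $\varepsilon>0$, the norm and the periods of $\omega_x$ on a good line are
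$$O(|\tau-t_j|^{-1/2+\varepsilon})\ \text{ at } t_j,\qquad O(|\tau|^{-\varepsilon})\ \text{ at }\infty. \tag{3.2}$$

**Lemma 3.4.** *Let $0\ne y\in B$. Then $V$ has no non-zero invariant vector on a general line parallel to $y$. In particular, $\nabla_y\omega_z\not\equiv0$ for $z\ne0$, and $\Delta$ is not invariant under the translations by $\mathbb Cy$.*

*Proof.* Over a Zariski open set, the projection $U\to B/\mathbb Cy$ is a topological fibration. The invariants along its fibers form a local subsystem of $V$. If this subsystem is non-zero, it is all of $V$.

In that case, as in Proposition 2.3, the variation and the covectors are constant along these lines. So $\nabla_y\omega_z=0$ for all $z$. By (2.1), $\omega_y$ is then a global flat section, contradicting irreducibility. ∎

**Proposition 3.5.** *Suppose that $r\ge3$ and that every local monodromy is a transvection or has order $6$. Then some component of $\Delta$ is not a hyperplane.*

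*Proof.* Suppose that $\Delta$ is a union of hyperplanes. Let $\Sigma\subset\mathbb CP^r$ be a codimension two intersection in the arrangement completed by the hyperplane at infinity. Take a good line passing close to a general point of $\Sigma$. Let $T_1,\dots,T_p$ be the monodromies around its nearby finite punctures, and let $\gamma$ be the monodromy of a loop enclosing them.

The local monodromy group at $\Sigma$ is generated by $T_1,\dots,T_p$ and a central element $\zeta$, described as follows.

- If $\Sigma$ is not at infinity, then $\zeta=\gamma$. We put $\epsilon=1$.
- If $\Sigma$ is at infinity, then $\zeta$ is the monodromy of a loop enclosing all the other finite punctures, and $\zeta\gamma$ is that of a loop enclosing all finite punctures. We put $\epsilon=-1$.

The space $\ker(\zeta+\epsilon)$ is preserved by $T_1,\dots,T_p$. By Lemma 3.2 it is fixed by all the other $T_j$. If it were non-zero, it would be all of $V$, and every component of $\Delta$ would pass through $\Sigma$. This contradicts Lemma 3.4. So $-\epsilon$ is not an eigenvalue of $\zeta$.

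Put $I_j=\operatorname{im}(T_j-1)$ for $j\le p$. The element $\zeta$ commutes with $T_j$ and preserves a lattice in $I_j$. It therefore acts on $I_j$ either as $\epsilon$ or, possibly when $T_j$ has order $6$, as a non-real sixth root of unity. We claim that $T_1,\dots,T_p$ commute.

*First case: $\zeta=\epsilon$ on $I_i$.* We show that $\gamma$ fixes $I_i$. This is clear if $\epsilon=1$, so let $\epsilon=-1$.

On $\ker(\zeta+1)$ the two loop monodromies $\gamma$ and $\zeta\gamma$ are opposite. By Lemma 3.2(3), their eigenvalues there are $\pm1$. Since $\zeta\gamma$ does not have the eigenvalue $1$, the element $\gamma$ is unipotent on $\ker(\zeta+1)\supset I_i$. Taking orthogonal complements in Lemma 3.2(1) gives $I_i\subset\operatorname{im}(\gamma-1)$. By Lemma 3.2(4), $\gamma$ fixes $I_i$.

Lemma 3.2(1) now shows that every $T_j$ with $j\le p$ fixes $I_i$. So $I_i\perp I_j$, and $T_i$ commutes with $T_j$.

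*Second case: $\zeta$ is non-real on both $I_i$ and $I_j$.* Both spaces lie in $V'=\ker(\zeta^4+\zeta^2+1)$, on which $\langle v,\zeta v\rangle$ is definite. So $T_i$ and $T_j$ generate a finite group on $V'$, and they act trivially on its symplectic complement.

On the sum of the eigenspaces of $\zeta|_{V'}$ with eigenvalues in the upper half-plane, they are complex reflections of order $6$. A finite subgroup of $PGL_2(\mathbb C)$ containing an element of order $6$ is cyclic or dihedral. In such a group all elements of order $6$ have the same eigenlines. Hence the two reflections commute, and the claim follows.

Fix a hyperplane of $\Delta$, with monodromy $T$. By the claim, $T$ is central in the local group at each $\Sigma$ contained in its closure. Therefore $\operatorname{im}(T-1)$ defines a local subsystem in a neighborhood of a general projective line in that hyperplane. This neighborhood contains good lines, which contradicts irreducibility. ∎

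### 3.3. The Weyl group

Let $\ell$ be a good line, and put $\Lambda=MC(V|_\ell)$ and $n=\operatorname{rk}\Lambda$. The complex summands of $V|_\ell$ are Galois conjugate, and $\deg\Delta\ge2$ by Proposition 3.3. So (K) applies, and $\Lambda$ is irreducible over $\mathbb Q$.

For $\delta=(T_j-1)v$, put $a_j(\delta)=[v,c_j]$. By (3.1) this is a well-defined injection of $\operatorname{im}(T_j-1)$ into $\Lambda_t$. Let $P_j$ be its image.

The monodromy $\rho_j$ of $\Lambda$ around $t_j$ comes from a motion of $t$ supported near the disc bounded by $c_j$. So $\operatorname{im}(\rho_j-1)\subset P_j$, and equality holds by (K). Also by (K), $\rho_j$ is a reflection if $T_j$ is a transvection. It is a plane rotation of order $3$, $4$ or $6$ if $T_j$ has order $6$, $4$ or $3$ respectively.

Let $W$ be the group generated by all orthogonal reflections that preserve the lattice of $\Lambda_t$. It is a finite Weyl group.

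**Lemma 3.6.** *A lattice-preserving plane rotation $\rho$ of order $3$, $4$ or $6$ is a product of two reflections in $W$.*

*Proof.* Identify the rotation plane with $\mathbb C$ so that its lattice points form the ring $\mathbb Z[\rho]$. The orthogonal projection of the whole lattice lies in $(1-\rho)^{-1}\mathbb Z[\rho]$. On this module the trace $z+\bar z$ takes integer values. So the reflection $\sigma(z)=-\bar z$, extended by the identity on the orthogonal complement, preserves the lattice. The same is then true of the reflection $\sigma\rho$. ∎

Thus $W$ contains the monodromy group of $\Lambda$. In particular, it is irreducible of rank $n$.

**Proposition 3.7.** *If $r\ge3$, then $W$ is not of type $E_6$, $E_7$ or $E_8$.*

*Proof.* Suppose that it is. A product of two reflections in $W$ then has order at most $3$. So each $T_j$ is a transvection or has order $6$, and by Proposition 3.5 the hypersurface $\Delta$ has a non-linear component.

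All good lines are isotopic, so we may take $\ell$ close to a general tangent line of this component. Then two adjacent loops have the same monodromy, $T_1=T_2=T$.

The half twist exchanging $t_1$ and $t_2$ preserves $V|_\ell$. It therefore induces a lattice-preserving isometry $g$ of $\Lambda_t$. The image of $g-1$ consists of cycles supported in a disc around $t_1$ and $t_2$, so it lies in
$$P'=\{a_1(\delta)-a_2(\delta):\ \delta\in\operatorname{im}(T-1)\}.$$
The half twist carries one of the two loops to the other and preserves their product. It follows that $g$ acts on $P'$ as $-T^{\pm1}$. Thus $g$ and $\rho_1$ are either both reflections or both rotations of order $3$. By (3.1),
$$(a_1(\delta)-a_2(\delta))^2=2\,a_1(\delta)^2 .$$
So $P'$ is isometric to $P_1$ with its form multiplied by $2$.

All roots of $W$ are conjugate. By Lemma 3.6, the spaces $P_1$ and $P'$ are both spanned by a root, or both spanned by a subsystem of type $A_2$. Hence they are isometric over $\mathbb Q$. It follows that $2$ is a rational square or a norm from $\mathbb Q(\sqrt{-3})$, and it is neither. ∎

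## 4. Half-derivatives of the periods

Let $\mathcal P$ be the set of pairs $(b,e)\in U\times B$ for which $\tau\mapsto b+\tau e$ is a good line. The spaces $\Lambda_0$ of these lines form a local system on $\mathcal P$ with finite monodromy, again denoted by $\Lambda$. We define
$$\varphi_x(b,e)=\big[\omega_x(b+\tau e)\,\tau^{-3/2}d\tau\big]\in\Lambda_{b,e}\otimes\mathbb C .$$

To see that this class lies in $IH$, let $\beta$ be the local primitive of the form at $\tau=0$, obtained by termwise integration. Let $\psi$ be a cut-off function equal to $1$ near $0$. Subtracting $\nabla(\psi\beta)$ from the form gives a closed form $\alpha$, which is $L^2$ by (3.2).

The pairing of $\varphi_x$ with a flat section of $\Lambda$ is an integral over a compact twisted cycle. So $\varphi_x$ is holomorphic. Substitution in this integral and (2.1) give, in flat frames,
$$\varphi_x(b,\lambda e)=\lambda^{1/2}\varphi_x(b,e),\qquad \partial^b_y\varphi_x=\partial^b_x\varphi_y,\qquad\partial^e_y\varphi_x=\partial^e_x\varphi_y. \tag{4.1}$$
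Here $\partial^b$ and $\partial^e$ denote derivatives in the first and second argument. The monodromy of $\Lambda$ along the circle $\lambda\mapsto(b,\lambda e)$ is $-1$.

**Lemma 4.1.** *For fixed $b$ and $x$ we have $|\varphi_x(b,e)|\le\mathrm{const}\cdot|e|^{1/2}$.*

*Proof.* By (4.1) we may assume that $|e|=1$. Choose the support of $\psi$ in a disc $|\tau|<\tau_0$ whose closure maps into $U$ for all such $e$.

With the appropriate sign, $|\varphi_x|^2=\int\langle\alpha\wedge\bar\alpha\rangle$, and this Hermitian form is positive on type $(1,1)$. Outside the disc, $\alpha$ is an $F$-valued $(1,0)$-form. It has type $(2,0)$ there, so the integrand is non-positive. The integral over the disc is bounded uniformly in $e$. ∎

The next statement is a form of Abel's inversion formula. We write $\varphi_x(s)=\varphi_x(b+se,e)$.

**Proposition 4.2.** *There is an isomorphism $V_b\cong IH(\Lambda|_\ell\otimes\mathcal K_0)$ of rational vector spaces, locally constant in $(b,e)$, which takes $2\pi\,\omega_x(b)$ to the class of $\varphi_x(s)s^{-1/2}ds$. This form is square-integrable.*

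*Proof.* For $\delta\in\operatorname{im}(T_j-1)$, put $p(\tau)=\langle\omega_x(b+\tau e),\delta\rangle$. Up to sign,
$$(\varphi_x(s),a_j(\delta))=\mathrm{f.p.}\!\int_{t_j}^sp(\tau)(\tau-s)^{-3/2}d\tau ,$$
where f.p. denotes the finite part. The classes $a_j(\delta)$ span $\Lambda_s$.

Near each singular point $t_k$, split the integral at distance $|s-t_k|/2$ from $s$. Near infinity, split it at distance $|s|/2$ from $s$. After shrinking $\varepsilon$ if necessary, (3.2) gives
$$\varphi_x(s)=O(|s-t_k|^{-1+\varepsilon})\ \text{ at } t_k,\qquad \varphi_x(s)=O(|s|^{-1/2-\varepsilon})\ \text{ at }\infty .$$
This proves square-integrability.

Since $\operatorname{im}(\rho_j-1)=P_j$, the dual of $IH(\Lambda|_\ell\otimes\mathcal K_0)$ is spanned by the paths from $t_j$ to $0$ with coefficients $a_j(\delta)$. Near $t_j$, the function $p$ is a convergent series in powers $(\tau-t_j)^a$ with $a>-\frac12$. Applying Euler's beta integral termwise, and then continuing analytically, we get
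$$\int_{t_j}^t\Big(\mathrm{f.p.}\!\int_{t_j}^s\frac{p(\tau)\,d\tau}{(s-\tau)^{3/2}}\Big)\frac{ds}{(t-s)^{1/2}}=\Gamma(-\tfrac12)\Gamma(\tfrac12)\,p(t)=-2\pi\,p(t).$$

The vectors $\delta$ span $V_b$. So integration of the forms $\varphi_x(s)s^{-1/2}ds$ maps the dual of $IH(\Lambda|_\ell\otimes\mathcal K_0)$ onto $2\pi\Gamma_b\subset B^*$. Both spaces have dimension $2r$ by (K), so this map is an isomorphism. It is rational and depends continuously on $(b,e)$, hence it is locally constant. Its dual is the required isomorphism. ∎

**Proposition 4.3.** *The kernel of $x\mapsto\varphi_x(b,e)$ has dimension at most one. In particular, $n\ge r-1$.*

*Proof.* The function $\log|\varphi_x(b,\cdot)|$ is plurisubharmonic. By Lemma 4.1 and the argument of Lemma 2.1, if $\varphi_x(b,\cdot)$ has a zero then it vanishes identically. So the kernel is a subspace $N_b\subset B$ that does not depend on $e$.

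Let $x\in N_b$. On a good line through $b$ we then have
$$\omega_x\tau^{-3/2}d\tau=-2\nabla(\tau^{-1/2}\sigma),\qquad\text{that is,}\qquad\sigma-2\tau\nabla_e\sigma=\omega_x,$$
for a section $\sigma$ of $\mathcal V$ that is holomorphic away from the punctures. Its Laurent series shows that $\sigma$ is holomorphic at $0$, with $\sigma(0)=\omega_x(b)$.

At each $t_j$ and at infinity, $\tau^{-1/2}\sigma$ is the sum of a radial primitive, which tends to zero, and an invariant flat section. By (H2), $\|\sigma\|\le\mathrm{const}\cdot(1+|\tau|)^{1/2}$. Lemma 2.1 shows that $\sigma$ lies in $F$.

So $\sigma=\omega_X$, and (Q) gives $|X|\le\mathrm{const}\cdot(1+|\tau|)$. Thus $X=x+\tau w$ for some $w\in B$, and the equation becomes
$$\nabla_e(\omega_X)=\tfrac12\omega_w. \tag{4.2}$$
At $\tau=0$ this says that $w=Ae$, where the linear map $A$ is determined by
$$\omega_{Ae}(b)=-2(\nabla_e\omega_x)(b). \tag{4.3}$$
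Hence $X$ is the restriction of a single affine vector field $X(u)=x+A(u-b)$, independent of the line.

By (4.2), the form $\omega_{X(s)}(\tau-s)^{-3/2}d\tau$ equals $-2\nabla((\tau-s)^{-1/2}\omega_X)$ for each $s$. So $X(u)\in N_u$ on a dense set of points $u$, and by continuity for all $u\in U$.

Let $\mathfrak X$ be the space of affine vector fields with this last property. We have shown that the evaluation map $\mathfrak X\to N_b$ is surjective. It is also injective. Indeed, if $X(b)=0$, then $\varphi_{Ae}$ vanishes along the whole line $b+\mathbb Ce$, and Proposition 4.2 gives $Ae=0$.

Consequently, (4.3) holds for every $X\in\mathfrak X$ at every point $b$, with $x=X(b)$. Equivalently,
$$\nabla_z(\omega_X)=\tfrac12\omega_{Az}\qquad\text{for all }z\in B.$$
Flatness and (2.1) now give $\nabla_y\omega_{Az}=\nabla_{Ay}\omega_z$. If $Ay=\lambda y$ with $y\neq0$, then $\nabla_y\omega_{(A-\lambda)z}=0$ for all $z$. By Lemma 3.4, $A$ is the scalar $\lambda$.

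If $\lambda=0$, then $\omega_X$ is flat, so $X=0$. Therefore $\dim\mathfrak X\le1$. ∎

## 5. Reconstruction of the spectral curves

We now assume that $r\ge5$.

### 5.1. A normal form

Suppose that $\Lambda|_\ell$, possibly after adding a trivial summand of rank one, has a rational basis on which the monodromy acts by signed permutations. In the cases below the action on the coordinate axes is transitive, because $\Lambda|_\ell$ is irreducible.

This local system is then $f_*\chi$. Here $f:Z\to\mathbb CP^1$ is a connected branched cover, unramified over $0$, and $\chi$ is a rank one local system on an open subset of $Z$ with monodromy $\pm1$. The coordinates $\varphi^k_x$ of $\varphi_x$ are the branches of a $\chi$-valued function $\tilde\varphi_x$ on $Z$.

Let $Y\to Z$ be the double cover of compact curves defined by $\chi\otimes f^*\mathcal K_0$. It is branched at every point of $f^{-1}(0)$. Since $IH(\mathcal K_0)=0$, Proposition 4.2 gives
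$$V_b\cong H^1(Y,\mathbb Q)^-,\qquad 2\pi\,\omega_x\longmapsto\tilde\varphi_x\,f^{-1/2}df. \tag{5.1}$$
The forms on the right are square-integrable, hence holomorphic on $Y$. So (5.1) is an isomorphism of Hodge structures, and the functions $\tilde\varphi_x$ are meromorphic on the cover defined by $\chi$. As $(b,e)$ moves in a small open set, the covers $Y\to Z$ form a holomorphic family.

**Proposition 5.1.** *On some open subset of $\mathcal P$ there is a flat basis as above in which one coordinate of $\varphi$ has the form*
$$\varphi^1_x(b,e)=h_b(x)\,h_b(e)^{1/2}. \tag{5.2}$$
*Here $h_b\in B^*$ is non-zero and depends holomorphically on $b$ alone.*

*Proof.* By Proposition 4.3 we have $n\ge4$.

*The case $n\ge5$.* By Proposition 3.7, $W$ is of classical type. It acts by signed permutations on $\Lambda$, or by permutations on $\Lambda\oplus\mathbb Q$ in type $A_n$. Thus $\deg f\ge5$, and the cover $Y\to Z$ has at least six branch points, their number being even. Let $\eta$ be the square root of the branch divisor that defines this cover.

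Fix $b$ and vary $e$. By (5.1), the Hodge structure $H^1(Y)^-$ stays constant. The codifferential of the period map on the moduli space of such double covers is the multiplication map
$$\operatorname{Sym}^2H^0(Z,K\eta)\to H^0(Z,K^2\eta^2),$$
see [NO, §2.1]. It is surjective because $\deg K\eta\ge2g(Z)+1$ [Mu]. So the family of covers $Y\to Z$ is locally trivial in $e$.

By (5.1), the functional $x\mapsto\varphi^1_x(b,e)$ is proportional to evaluation at one ramification point of $Y\to Z$. It is non-zero because $K\eta$ has no base points. By local triviality, its direction does not depend on $e$.

So $\varphi_x^1=h(x)G(e)$ for a covector $h$ and a function $G$. By (4.1), $dG$ is proportional to $h$, and $G$ is homogeneous of degree $\frac12$. Rescaling $h$ gives (5.2).

*The case $n=4$.* Now $r=5$, and $x\mapsto\varphi_x$ is surjective. Fix a general $b$. Restrict $\Lambda$ to a general affine line in the space of directions $e$. Its local monodromies $g_1,\dots,g_m$ generate the monodromy group $G_b$ in the variable $e$, and $g_1\cdots g_m=-1$.

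Choose $x_1,\dots,x_4$ with $\det(\varphi_{x_1},\dots,\varphi_{x_4})\not\equiv0$. By Lemma 4.1, the square of this determinant is a polynomial of degree $4$ in $e$.

A bounded function with monodromy $e^{2\pi\sqrt{-1}a}$, where $0\le a<1$, vanishes to order at least $a$. Since $g_i$ is orthogonal, our polynomial vanishes to order at least $\operatorname{rk}(g_i-1)$ at the $i$-th puncture. Hence
$$\textstyle\sum_i\operatorname{rk}(g_i-1)\le4 .$$

From $g_2\cdots g_m=-g_1^{-1}$ we get $\operatorname{im}(g_1+1)\subset\sum_{i\ge2}\operatorname{im}(g_i-1)$. So $\operatorname{rk}(g_1-1)+\operatorname{rk}(g_1+1)\le4$. Therefore $g_1$ is an involution and the inclusion is an equality. The same holds after a cyclic permutation of the indices.

Thus $\Lambda$ is the orthogonal sum of the rational subspaces $\Lambda_i=\operatorname{im}(g_i-1)$. The group $G_b$ acts on the non-zero summands by distinct characters of order two.

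Consider the coordinates of the $\Lambda_i$-components of the $\varphi_x$. The product of any two of them is single-valued, so by Lemma 4.1 it is a linear form in $e$. Hence the $\Lambda_i$-component is $h_i(e)^{1/2}v_i(x)$, with $h_i$ and $v_i$ linear. By (4.1), $v_i(x)$ is $h_i(x)$ times a fixed vector. Surjectivity of $\varphi$ then shows that each non-zero $\Lambda_i$ is a line.

The projection $\mathcal P\to U$ is a fibration over a Zariski open set. So $G_b$ is normal in the monodromy group of $\Lambda$ on $\mathcal P$. The latter group therefore permutes the four lines, and it acts by signed permutations on their primitive lattice vectors. This gives the basis and (5.2).

In both cases $h_b(x)=\varphi_x^1/(\varphi^1_e)^{1/3}$, which is holomorphic in $b$ wherever $\varphi_e^1\ne0$. ∎

### 5.2. The proof of Theorem 1.1

It remains to prove the converse assertion. We work near a point $(b_0,e_0)$ at which (5.2) holds and $h_{b_0}(e_0)\ne0$. We take $b_0$ as the origin of $B$.

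*Local quadratic differentials.* By (4.1), the 1-form $\alpha_e=h(e)^{1/2}h$ is closed near $0\in B$ for every $e$ near $e_0$. In particular, $h=\mu\,dz$ for some local submersion $z$.

The closedness of $\alpha_e=(\mu^3\partial_ez)^{1/2}dz$ says that $\mu^3\partial_ez$ is a function of $z$ alone. We call this function $-q_e(z)$. It is linear in $e$, so it is defined for all $e\in B$. We have
$$\alpha_e^2=-q_e(z)\,dz^2,\qquad\frac{\partial_xz}{\partial_ez}=\frac{q_x(z)}{q_e(z)}. \tag{5.3}$$

Thus each level set of $z$ has a constant conormal direction. It is an open subset of a hyperplane
$$Q_u(z):=q_0(z)+\sum_iu_iq_i(z)=0 .$$
Here $q_1,\dots,q_r$ correspond to the standard basis of $B$, and $q_0$ is a further holomorphic function of $z$.

From now on we put $e=e_0$. We reparametrize $z$ so that $z(te)=t$. Then $q_0=-zq_e$.

*The curve.* Let $u$ be close to $0$, and consider the covers $Y\to Z\to\mathbb CP^1$ attached to $(u,e)$. On the first sheet of $Z$ near $f=0$, the function $z(u+fe)$ is a local coordinate. On this sheet, (5.2), (5.3) and the equation of the level sets give
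$$q_x\,dz^2=-\tilde\varphi_x\tilde\varphi_e\,df^2,\qquad Q_u\,dz^2=-f\,q_e\,dz^2=f\,\tilde\varphi_e^{\,2}\,df^2. \tag{5.4}$$

The right-hand sides are meromorphic quadratic differentials on all of $Z$. So $q_0\,dz^2$ also extends to $Z$. Hence $z=-q_0/q_e$ and all the $q_i(z)$ extend to meromorphic functions on $Z$.

The field of germs $\mathbb C(z,q_1,\dots,q_r)$ is therefore the function field of a compact curve $C$. This curve does not depend on $u$. Each $Z$ maps onto $C$, and the differentials (5.4) are pulled back from $C$. From now on we write $q_x$ and $Q_u$ for these quadratic differentials on $C$.

*The periods.* Let $Y_u$ be the normalization of the double cover $y^2=Q_u$ of $C$. By (5.4), setting $y=\tilde\varphi_ef^{1/2}df$ defines a map $Y\to Y_u$ that commutes with the involutions. Under this map $q_x/y$ pulls back to $-\tilde\varphi_xf^{-1/2}df$. In particular, $q_x/y$ is holomorphic.

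The pull-back $H^1(Y_u)^-\to H^1(Y)^-$ is injective. By (5.1) its image contains all anti-invariant holomorphic forms, so it is an isomorphism. After multiplying all the differentials by one constant, we obtain
$$V_u\cong H^1(Y_u,\mathbb Q)^-,\qquad\omega_x\longmapsto q_x/y. \tag{5.5}$$

The period spaces of our system and of the family $Y_u$ therefore agree on an open set. Both are local systems of holomorphic 1-forms with countable stalks. So they agree as local systems near a point, and by analytic continuation they agree wherever both are defined.

*The polar parts.* For general $u$, write $\operatorname{div}Q_u=A+R_u$, where $A$ is the fixed part. By Bertini's theorem, $R_u$ is reduced and disjoint from $A$. The differentials $q_1,\dots,q_r$ are independent, so $\deg R_u\ge r-1\ge4$.

For a meromorphic quadratic differential $q$ on $C$, the form $q/y$ is holomorphic on $Y_u$ exactly when $\operatorname{div}q\ge\lfloor A/2\rfloor$. Hence (5.5) gives
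$$\{q_x:x\in B\}=H^0(C,K^2(D)),\qquad D:=-\lfloor A/2\rfloor .$$

The branch divisor of $Y_u\to C$ is the zero divisor of $Q_u$ as a section of $K^2(2D)$. It has degree at least $4$. So $\deg K(D)\ge2$, and $K^2(D)$ has no base points.

Suppose that $A$ had a positive coefficient $A_p$. All the $q_x$ would then vanish at $p$ to order at least $A_p>\lfloor A_p/2\rfloor$, and $p$ would be a base point. Hence $A\le0$, and $D$ is effective.

Thus $u\mapsto Q_u$ identifies $B$ with $q_0+H^0(C,K^2(D))$. Here $q_0\in H^0(C,K^2(2D))$, and the general member has simple zeros as a section of $K^2(2D)$. By (5.5), the system is isogenous to this rank 2 Hitchin system. ∎

### 5.3. The proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* Split $V$ into simple variations and apply Proposition 2.3. Then apply Theorem 1.1 to each non-constant factor with $r\ge5$. ∎

*Proof of Corollary 1.3.* The Hamiltonian vector field of $\xi\circ H$ is translation invariant on each smooth fiber. By (1.2), its squared length is at most $\mathrm{const}\cdot|\xi|^2(1+|u|)$.

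Averaging the Kähler form of the fiber over translations gives the flat form in the same class. So (2.2) holds for the real polarization defined by the Kähler class. Any two flat polarizations differ by a flat endomorphism with constant positive eigenvalues, so their Hodge norms are uniformly equivalent. Hence (Q) holds, and Theorem 1.1 applies.

Let $L$ be the relatively ample bundle, and let $A_u$ be the group of translations of $M_u$. For $m\in M_u$, let $L_m$ be the pull-back of $L$ under the map $a\mapsto a+m$. The map
$$M_u\to\operatorname{Pic}^0(A_u),\qquad m\mapsto L_m\otimes[-1]^*L_m^{-1},$$
is finite, unramified and holomorphic in $u$.

Compose it with an isogeny to the Prym variety of $Y_u\to C$, provided by (5.5). By [BNR], this Prym variety parametrizes the rank 2 Higgs bundles with spectral curve $Y_u$ and a fixed determinant. ∎

We also check the claim in Remark 1.4 about the metrics of [BB]. The affine coordinates on (1.1) can be written as $\int\operatorname{tr}(\theta^2)\,\nu$, where $\theta$ is the Higgs field and $\nu$ is a smooth Beltrami differential supported in a fixed disc away from $D$. In the $L^2$ metric, their differentials are bounded by a multiple of $\sup|\theta|$ over that disc.

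Simpson's main estimate bounds this supremum by an affine function of the size of the eigenvalues of $\theta$ on a slightly larger disc [Mo, §2]. These eigenvalues are $O((1+|H|)^{1/2})$, which gives (1.2).

### 5.4. The case $r=4$

The following family shows that Theorem 1.1 fails for $r=4$. Its abelian varieties are those studied in [CZ], and we claim no novelty for the example.

Let $\{G=0\}\subset\mathbb CP^3$ be a smooth cubic surface, and let $B$ be the space of linear forms on $\mathbb C^4$. For $u\in B$, consider the cubic threefold $X_u=\{G+w^2u=0\}\subset\mathbb CP^4$. Let $V_u$ be the part of $H^3(X_u)(1)$ that is anti-invariant under $w\mapsto-w$. Its Hodge bundle has the frame
$$\omega_x=\operatorname{Res}\frac{x\,\Omega}{(G+w^2u)^2},\qquad x\in B,$$
where $\Omega$ is the standard homogeneous volume form. Relation (2.1) holds by differentiation. Rescaling $w$ gives $\|\omega_x(tu)\|^2=|t|^{-1}\|\omega_x(u)\|^2$.

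The discriminant is the cone over the dual surface of $\{G=0\}$, and at its general point $X_u$ is nodal. For a nodal hypersurface in a fourfold, the Hodge and pole order filtrations agree up to poles of order two [MP, Theorem D]. Since $H^0(\Omega^3_{\mathbb CP^4}(3))=0$, the four rational forms above remain independent in $H^4(\mathbb CP^4\setminus X_u)$.

They are therefore detected by cycles that persist for nearby $u$, and such cycles have bounded Hodge norm. So the constant covectors are bounded near general points of the discriminant. By (H1) they are locally bounded on all of $B$, and homogeneity gives (2.2).

The system is not constant, so $\Delta$ is the whole of this irreducible cone. It is not a cylinder, so the system is indecomposable. The conormal directions of $\Delta$ fill the cubic surface. For a rank 2 Hitchin system they are evaluations at points of $C$, and so lie on a curve. Hence this system is not isogenous to a rank 2 Hitchin system.
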